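\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lema}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{teo}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\title{Vanishing density of harmonic measure and a sharp Makarov law in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^{n+1}$, $n\geq2$, be an arbitrary open set with harmonic measure $\omega$, and let $\beta(x,r)$ measure how far $\Omega$ is from a half-space in $B(x,r)$. We show that at $\omega$-almost every point where $\int_0^1\beta(x,r)^4\,\frac{dr}r<\infty$, harmonic measure behaves as in a simply connected planar domain: the ratio $\omega(B(x,r))/r^n$ either has a positive finite limit or oscillates between $0$ and $\infty$. The exponent $4$ is optimal. We also prove a version of Makarov's law of the iterated logarithm that holds in every open set. It implies that the harmonic measure of a $\delta$-Reifenberg flat domain has dimension $n+O(\delta^3)$, and this order is attained on both sides of $n$.
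\end{abstract}

\section{Introduction}

The subject of this paper is the relation between the size of harmonic measure at small scales and the shape of the boundary. Given an open set $\Omega\subset\R^{n+1}$ and a pole $p\in\Omega$, we write $\omega=\omega_\Omega^p$ and
\[
\Theta(x,r)=\frac{\omega(B(x,r))}{r^n},\qquad Z=\Big\{x:\lim_{r\to0}\Theta(x,r)=0\Big\}.
\]
In the plane, harmonic measure has dimension at most one by a theorem of Jones and Wolff \cite{JW}, and $\omega(Z)=0$ by a theorem of Wolff \cite{W2}. More is true for simply connected domains. Makarov's law of the iterated logarithm \cite{Mak} bounds $\log\Theta(x,r)$ from above by a multiple of $(\log\frac1r\,\log\log\log\frac1r)^{1/2}$ at $\omega$-almost every point. Further, by the work of McMillan, Makarov, Pommerenke and Choi \cite{Mc,Mak,Po,Ch}, at $\omega$-almost every point either $\Theta(x,r)$ has a positive finite limit, or its lower and upper limits are $0$ and $\infty$.

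For $n\geq2$, Bourgain \cite{B} showed that the dimension of $\omega$ stays away from $n+1$. Very recently, Colbrook and Sadeghi \cite{CS} and Badger and Jain \cite{BJa} have lowered the bound to $n+e^{-2}$. However, all the planar statements above fail. Wolff \cite{W} and Lewis, Verchota and Vogel \cite{LVV} constructed snowflakes whose harmonic measure has dimension larger than $n$, so that $\omega(Z)>0$, and others for which it is smaller than $n$. Lloret and Tolsa \cite{LT} have proved that $\Theta(x,\cdot)$ is not almost monotone at $\omega$-almost every $x\in Z$, and they point out how little is known about the geometry of such sets.

Our purpose is to find how much roughness is needed for the planar theory to break down. For $z\in\R^{n+1}$ and $r>0$, set
\[
\beta(z,r)=\inf_H\,\sup\Big\{\frac{\dist(\xi,\partial H)}r:\ \xi\in B(z,r)\cap(\Omega\triangle H)\Big\},
\]
where $H$ runs over all open half-spaces and $\sup\emptyset=0$. Notice that $\beta\leq1$. For $0\leq r\leq1$ we denote
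\[
J_q(x,r)=\int_r^1\beta(x,t)^q\,\frac{dt}t.
\]
Rectifiability is classically detected by square functions such as $J_2$ (see \cite{BJ}, for example). Our main result says that the planar behavior persists far beyond rectifiability, and that it is governed by $J_4$.

\begin{teo}\label{teo:main}
Let $n\geq2$ and let $\Omega\subset\R^{n+1}$ be open. At $\omega$-almost every $x$ such that
\[
\int_0^1\beta(x,r)^4\,\frac{dr}r<\infty,
\]
one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item the limit $\lim_{r\to0}\Theta(x,r)$ exists, and it is positive and finite;
\item $\liminf_{r\to0}\Theta(x,r)=0$ and $\limsup_{r\to0}\Theta(x,r)=\infty$.
\end{enumerate}
The points of type (i) form an $n$-rectifiable set on which $\omega$ and $\HH^n$ are mutually absolutely continuous. Those of type (ii) form a set of zero $\HH^n$ measure.
\end{teo}

The second result is a law of the iterated logarithm that requires no assumption on the open set or on the point.

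\begin{teo}\label{teo:lil}
Let $n\geq2$ and let $\Omega\subset\R^{n+1}$ be open. For $\omega$-almost every $x$ there is $C_x<\infty$ such that, for all small $r$,
\[
|\log\Theta(x,r)|\leq C\sqrt{J_2(x,r)\,\Big(J_4(x,r)+\log\log\big(10+J_2(x,r)\big)\Big)}+C_x,
\]
where $C$ depends only on $n$.
\end{teo}

When $J_4(x,0)<\infty$ this is Makarov's bound, with $J_2(x,r)\leq\log\frac1r$ in place of $\log\frac1r$. The term $J_4$ is the correction needed in higher dimensions. The next theorem shows that it has the right size.

\begin{teo}\label{teo:examples}
Let $n\geq2$, $0\leq\alpha<1/4$, $\sigma\in\{1,-1\}$, and let $\delta>0$ be small enough depending on $n$. There is a bounded domain $\Omega\subset\R^{n+1}$ such that
\[
\beta(x,r)\leq\delta\,\Big(\log\frac er\Big)^{-\alpha}\qquad\text{for all }x\in\partial\Omega,\ 0<r\leq1,
\]
and such that, for $\omega$-almost every $x$ and all small $r$,
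\[
\sigma\log\Theta(x,r)\leq-c\,\delta^3\Big(\log\frac1r\Big)^{1-3\alpha},
\]
where $c>0$ depends only on $n$. In particular, $\omega(Z)=1$ if $\sigma=1$.
\end{teo}

From these three theorems we obtain the following.

\begin{coro}\label{coro}
Let $n\geq2$ and let $\Omega\subset\R^{n+1}$ be open.
\begin{enumerate}[label=\alph*)]
\item We have $J_4(x,0)=\infty$ for $\omega$-almost every $x\in Z$. This is false for every exponent larger than $4$.
\item If $\limsup_{r\to0}\beta(x,r)\leq\delta$ for $\omega$-almost every $x$, then, $\omega$-almost everywhere,
\[
n-C\delta^3\leq\liminf_{r\to0}\frac{\log\omega(B(x,r))}{\log r}\leq\limsup_{r\to0}\frac{\log\omega(B(x,r))}{\log r}\leq n+C\delta^3.
\]
Both bounds are optimal for small $\delta$, up to the value of $C=C(n)$.
\end{enumerate}
\end{coro}

Part b) applies to Reifenberg flat domains. For these, the estimates of Kenig and Toro \cite{KT} imply that the dimension of $\omega$ tends to $n$ as $\delta\to0$, and the boundary has dimension at most $n+C\delta^2$ by Mattila and Vuorinen \cite{MV}. To our knowledge, no cubic bound was available, and the alternative in Theorem \ref{teo:main} was known for $n\geq2$ only under hypotheses that force case (i). Our results do not determine the largest possible dimension of harmonic measure, which remains unknown.

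Let us describe the main idea. Let $u$ be the Green function and $w=\log|\nabla u|$. The planar theory rests on the fact that $w$ is harmonic away from the critical points. In higher dimensions, $-\Delta w$ is the scalar curvature of the level surfaces of $u$. In scale invariant units it has size $\beta^2$, the same as $|\nabla w|^2$, so it cannot be treated as an error. We transport an orthonormal frame along the gradient lines, and we use its connection form to build a vector field $V$ of size $\beta^2$ such that
\[
\dv(\nabla w+V)=-\nabla w\cdot V+O(\beta^4).
\]
Thus $w$ behaves like a martingale with increments $|\nabla w|$ plus a drift of size $|\nabla w|\beta^2$. Completing the square removes the drift at the cost of $\beta^4$.

Some of the ingredients have a history. Writing curvature as a divergence by means of a moving frame is a classical device (see \cite{He}). Wolff \cite{W} found that, for a single small perturbation of a half-space, the entropy of harmonic measure first changes at third order. Our examples are snowflakes of his type. The curvature of level surfaces along gradient lines also appears, in a different way, in \cite{BJa}.

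The paper is organized as follows. In Section 2 we deduce Corollary \ref{coro} and we estimate the Green function at flat scales. Section 3 contains the construction of $V$ and a stopping inequality. Theorems \ref{teo:main}, \ref{teo:lil} and \ref{teo:examples} are proved in Sections 4, 5 and 6.

\section{Preliminaries}

Unless we say otherwise, the constants $c$, $C$ and those implicit in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $n$. Other dependences are shown by subscripts. We will use a parameter $\ve_0>0$, small enough depending on $n$. The constants just mentioned do not depend on it. We write $d(z)=\dist(z,\partial\Omega)$.

\subsection{Proof of Corollary \ref{coro} using the main theorems}

The first assertion in a) is contained in Theorem \ref{teo:main}. Given $q>4$, Theorem \ref{teo:examples} with $1/q<\alpha<1/4$ and $\sigma=1$ gives a domain with $\omega(Z)=1$ and $J_q(x,0)<\infty$ on the whole boundary. Under the assumption in b) we have $J_q(x,r)\leq(\delta^q+o(1))\log\frac1r$. So Theorem \ref{teo:lil} yields $|\log\Theta(x,r)|\leq(C\delta^3+o(1))\log\frac1r$. The optimality is Theorem \ref{teo:examples} with $\alpha=0$.

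\subsection{Flatness coefficients}

It is clear from the definition that
\begin{equation}\label{eq:mono}
r\beta(z,r)\leq r'\beta(z',r')\qquad\text{if }B(z,r)\subset B(z',r').
\end{equation}
We say that a unit vector $\nn$ \emph{fits} $\Omega$ in $B(x,r)$ with error $h$ if the points $z\in B(x,r)$ with $(z-x)\cdot\nn>h$ belong to $\Omega$ and those with $(z-x)\cdot\nn<-h$ do not. If $x\in\partial\Omega$, translating an optimal half-space shows that some vector $\nn_{x,r}$ fits $\Omega$ in $B(x,r)$ with error $2r\beta(x,r)$. If both $\nn$ and $\nn'$ fit $\Omega$ in $B(x,r)$ with error $h$, then
\begin{equation}\label{eq:normals}
|\nn-\nn'|\leq4h/r.
\end{equation}
To see this, test with the point $x+\frac r2\frac{\nn-\nn'}{|\nn-\nn'|}$.

We will work with the regularized coefficient
\[
b(z,t)=t^{1/8}+\sup_{r\geq t}\,(t/r)^{1/8}\beta(z,r).
\]
From \eqref{eq:mono} we get, for $t\leq t'$,
\begin{equation}\label{eq:b}
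\frac t{t'}\,b(z,t)\leq b(z,t')\leq\Big(\frac{t'}t\Big)^{1/8}b(z,t),\qquad b(z,t)\leq\Big(1+\frac{|z-z'|}t\Big)^2b(z',t).
\end{equation}
In particular, $b$ is locally Lipschitz and $|\nabla_zb|\leq2b/t$. Again by \eqref{eq:mono}, for $q=2,4$ we have $b(x,t)^q\lesssim t^{q/8}+\int_t^\infty(t/s)^{q/8}\beta(x,s)^q\frac{ds}s$. So, by Fubini's theorem,
\begin{equation}\label{eq:bJ}
\int_r^1b(x,t)^q\,\frac{dt}t\lesssim1+J_q(x,r).
\end{equation}

\subsection{Harmonic measure}

Let $\mathcal E$ be the fundamental solution of $-\Delta$ and set
\[
u(z)=\mathcal E(z-p)-\int\mathcal E(z-\xi)\,d\omega(\xi),\qquad M(x,r)=\sup_{B(x,r)}u.
\]
In $\R^{n+1}\setminus\{p\}$ the function $u$ is non-negative and subharmonic, with $\Delta u=\omega$. It coincides with the Green function in $\Omega$ and it vanishes in the interior of $\Omega^c$ (see \cite[Chapter IV]{La}). No regularity of $\Omega$ is needed for this. Testing with a bump function gives
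\begin{equation}\label{eq:upper}
\omega(B(x,r/2))\lesssim r^{n-1}M(x,r)\qquad\text{if }p\notin B(x,r).
\end{equation}

We will use the usual barrier estimate. If $v$ is subharmonic in $B(\xi,2r)$, $v\leq0$ in $B(\xi,r)$, and $v\leq M$ with $M\geq0$, then
\begin{equation}\label{eq:barrier}
v(z)\lesssim M\,\dist(z,B(\xi,r))/r.
\end{equation}
We also need the following theorem.

\begin{teo}[{\cite[Theorem 1.1]{AHM}}]\label{teo:seven}
Let $\Omega\subsetneq\R^{n+1}$ be open and connected, and let $E\subset\partial\Omega$ satisfy $0<\HH^n(E)<\infty$. If $\omega$ and $\HH^n$ are mutually absolutely continuous on $E$, then $E$ is $n$-rectifiable.
\end{teo}

\subsection{A lattice of cubes}\label{sec:cubes}

By \cite[Theorem 2.1]{KRS}, applied with ratio $1/4$, there is a nested sequence of Borel partitions $\mathcal D_k$ of $\partial\Omega$ with the following property. Each cube $Q\in\mathcal D_k$ has a center $x_Q\in Q$ such that, with $r_Q=6\cdot4^{-k}$,
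\begin{equation}\label{eq:cubes}
\partial\Omega\cap B(x_Q,r_Q/36)\subset Q\subset B(x_Q,r_Q/4).
\end{equation}
Cubes of different generations are regarded as different, and $S\subset Q$ means that $S$ is $Q$ or a descendant of $Q$. Disjoint cubes have disjoint balls $B(x_Q,r_Q/72)$. Hence a cube has at most $N_0=N_0(n)$ children. We fix
\[
K=16N_0^2.
\]

\subsection{The Green function on good balls}

The arguments in this subsection are of the familiar improvement of flatness type. We give the details because flatness is only assumed around one point.

\begin{lema}\label{lema:step}
Let $0<\epsilon\leq1/100$ and write $y=z_{n+1}$. Let $v\geq0$ be subharmonic in $B=B(0,1)$, harmonic in $B\cap\{y>\epsilon\}$, and zero in $B\cap\{y<-\epsilon\}$. Suppose that $M=\sup_Bv<\infty$ and set $m=\min_{a\geq0}\sup_B|v-ay_+|$. Then there is $a\in[0,CM]$ such that
\[
|v-ay_+|\lesssim\epsilon M+\min(a,m)\,|z|^2\qquad\text{in }B(0,1/2).
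\]
\end{lema}

\begin{proof}
By \eqref{eq:barrier}, $v\lesssim\epsilon M$ in $B(0,9/10)\cap\{y\leq2\epsilon\}$. Let $z_0=(0,2\epsilon)$ and $U=B(z_0,3/4)\cap\{y>2\epsilon\}$. Let $h$ be the bounded harmonic function in $U$ that equals $v$ on the spherical part of $\partial U$ and $0$ on the flat part. Then $0\leq v-h\lesssim\epsilon M$ in $U$.

Take $a=\partial_yh(z_0)\in[0,CM]$. Since $h\geq0$, the Poisson formula for the half-ball gives $h\lesssim a$ in $U\cap B(z_0,2/3)$. Also, if $a_0$ attains the minimum defining $m$, then $a_0\leq2M$, and so $|h-a_0(y-2\epsilon)|\lesssim m+\epsilon M$ in $U$. We apply odd reflection and Taylor's formula to $h$ and to $h-a_0(y-2\epsilon)$, and we get
\[
|h-a(y-2\epsilon)|\lesssim\min(a,m+\epsilon M)\,|z-z_0|^2\qquad\text{in }U\cap B(z_0,3/5).
\]
This proves the lemma where $y>2\epsilon$. Elsewhere, both $v$ and $ay_+$ are $O(\epsilon M)$.
\end{proof}

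Assume now that $d(p)\geq2$, which can be arranged by a dilation. We say that a ball $B(x,\rho)$, with $x\in\partial\Omega$ and $0<\rho\leq1$, is \emph{good} if
\[
\beta(x,r)\leq\ve_0\ \text{ for }\rho\leq r\leq1,\qquad\text{and}\qquad0<M(x,1)\leq KM(x,1/2).
\]
In that case $B(x,r)$ is also good for $\rho\leq r\leq1$. We set
\[
c_0=\ve_0^8,\qquad c_1=c_0/100,\qquad c_2=c_1^2.
\]
Notice that $b(x,r)\leq3\ve_0$ if $B(x,r)$ is good and $r\leq c_0$.

\begin{lema}\label{lema:linear}
If $B(x,r)$ is good, then $M(x,r)\approx M(x,r/2)$. If moreover $r\leq c_0$, there is $a\approx M(x,r)/r\approx\Theta(x,r)$ such that
\[
\big|u(z)-a\,((z-x)\cdot\nn_{x,r})_+\big|\lesssim b(x,r)\,ar\qquad\text{for }z\in B(x,r).
\]
\end{lema}

\begin{proof}
We take $x=0$ and we drop it from the notation. Set
\[
m(t)=\min_{a\geq0}\,\sup_{B(0,t)}|u-a(z\cdot\nn_t)_+|.
\]
Let $q>0$ be a small dimensional constant, and assume $\ve_0\leq q^2$.

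Suppose that $t\in[r,1]$ satisfies $0<M(t)\leq KM(t/2)$. Lemma \ref{lema:step}, rescaled and with $\epsilon=2\min(\ve_0,b(t))$, gives $a\lesssim M(t)/t$ such that
\begin{equation}\label{eq:step}
|u-a(z\cdot\nn_t)_+|\lesssim\epsilon M(t)+\min(at,m(t))\,|z|^2/t^2\qquad\text{in }B(0,t/2).
\end{equation}
Thus $M(t)\lesssim at+\ve_0M(t)$, and so $M(t)\approx at$. Using \eqref{eq:step} again, $M(s)=(1+O(q))\,as$ for $s=qt$ and $s=qt/2$. Hence
\[
M(qt)\leq KM(qt/2)\qquad\text{and}\qquad M(qt/2)\gtrsim qM(t).
\]
By \eqref{eq:step} and \eqref{eq:normals} we also have $m(qt)\lesssim b(t)M(t)+q^2m(t)$. So far the constants do not depend on $q$. Since $b(t)\leq q^{-1/8}b(qt)$, the quotient $e(t)=m(t)/(b(t)M(t))$ satisfies
\[
e(qt)\leq Cq^{7/8}e(t)+Cq^{-9/8}.
\]
We fix $q$ so that $Cq^{7/8}\leq1/2$.

By induction, all this applies to every $t=q^j\geq r$. As $e(1)\leq1$, we get $e(q^j)\lesssim1$. Choosing $j$ with $q^{j+1}<r\leq q^j$ and using \eqref{eq:normals} once more, we obtain $M(r)\approx M(r/2)$ and $m(r)\lesssim b(r)M(r)$.

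If $r\leq c_0$, then $m(r)\lesssim\ve_0M(r)$, and so the optimal $a$ is comparable to $M(r)/r$. For a standard bump function $\varphi$ supported in $B(0,r)$,
\[
\int\varphi\,d\omega=\int u\,\Delta\varphi=a\int_{\{z\cdot\nn_r=0\}}\varphi\,d\HH^n+O(\ve_0ar^n)\gtrsim ar^n.
\]
Thus $\Theta(0,r)\gtrsim a$. The converse inequality follows from \eqref{eq:upper} and $M(2r)\approx M(r)$.
\end{proof}

At the points of $\Omega\setminus\{p\}$ where $\nabla u\neq0$ we denote
\[
w=\log|\nabla u|,\qquad\nu=\frac{\nabla u}{|\nabla u|},\qquad\ell=\frac u{|\nabla u|},\qquad b(z)=b(z,\ell(z)).
\]

\begin{lema}\label{lema:interior}
Let $B(x,r)$ be good, with $3r\leq c_0$, and let $z\in\Omega$ satisfy $|z-x|\leq r\leq20\,d(z)$. Then $|\nabla u(z)|\approx\Theta(x,r)>0$ and, at the point $z$,
\[
\ell=(1+O(\ve_0))\,d,\qquad\ell\,\frac{|D^2u|}{|\nabla u|}\lesssim b(z)\approx b(x,r)\lesssim\ve_0.
\]
In particular, $|\nabla w|+|D\nu|\lesssim b/\ell$ and $\nabla\ell=\nu-\ell\nabla w=\nu+O(\ve_0)$.
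\end{lema}

\begin{proof}
Let $y(\xi)=(\xi-x)\cdot\nn_{x,3r}$. Then $|y(z)-d(z)|\leq6r\beta(x,3r)$, and so $y>0$ in $B(z,d(z)/2)$. By Lemma \ref{lema:linear} for $B(x,3r)$, the harmonic function $u-ay$ is $O(b(x,r)\,ar)$ in $B(z,d(z)/2)$. The lemma follows from the interior estimates for its derivatives and from \eqref{eq:b}.
\end{proof}

\section{Key theorem}

Let $\mathcal B$ be a non-empty family of good balls whose centers lie in a bounded set. We consider the $1$-Lipschitz function
\[
D(z)=\inf_{B(x,\rho)\in\mathcal B}\big(\rho+|z-x|\big)
\]
and the open sets
\[
W=\{z\in\Omega:\ D(z)<10\,d(z),\ D(z)<c_0/10\},\qquad\RR=\{z\in W:\ D(z)/8<\ell(z)<c_2\}.
\]
Lemma \ref{lema:interior} applies at every $z\in W$, with $r=2D(z)$ and with $x$ the center of some ball of $\mathcal B$. So $\RR$ is well defined. Since $\ell=(1+O(\ve_0))d$ in $W$, the sets
\begin{equation}\label{eq:compact}
\{z\in W:\ \ell\geq D/8,\ t\leq\ell\leq c_1\},\quad t>0,\qquad\text{are compact.}
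\end{equation}
The following is the main technical result of the paper.

\begin{teo}\label{teo:key}
There is a smooth vector field $V$ on $\RR$ such that
\begin{enumerate}[label=\alph*)]
\item $V\cdot\nabla u=0$ and $|V|\lesssim b^2/\ell$;
\item $\dv(\nabla w+V)=-\nabla w\cdot V+O(b^4/\ell^2)$;
\item $\partial_\nu V=2\big((\dv\nu)\,\kappa-\partial_\kappa\nu\big)+O(b^3/\ell^2)$, where $\kappa=\partial_\nu\nu$.
\end{enumerate}
\end{teo}

Property c) will only be used for the examples in Section 6.

\begin{proof}
\textbf{Step 1: the frames.} Along an integral curve of $\nu$ in $W$ we have $\partial_\nu\ell=1+O(\ve_0)$, and so both $\ell$ and $\ell-D/8$ increase. By \eqref{eq:compact}, the curve starting at $z\in\RR$ stays in $W$ until it meets the smooth hypersurface $\Sigma=W\cap\{\ell=c_1\}$. It does so transversally, at a point $\Pi(z)$ that depends smoothly on $z$. Any point $z'$ on this arc satisfies $|z'-z|\leq2\ell(z')$. Thus, by \eqref{eq:b},
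\begin{equation}\label{eq:bflow}
b(z')\leq9\,\big(\ell(z')/\ell(z)\big)^{1/8}\,b(z).
\end{equation}

Cover the unit sphere by two open caps. Fix a smooth orthonormal tangent frame on the closure of each cap, and a partition of unity subordinate to the caps. Composing this partition with $\nu\circ\Pi$ we obtain functions $\chi_1,\chi_2$ with $\chi_1+\chi_2=1$ and $\partial_\nu\chi_m=0$.

Fix one of the caps and consider the curves for which $\nu\circ\Pi$ belongs to it. At their endpoints in $\Sigma$, the frame of the cap composed with $\nu$ gives an orthonormal basis $e_1,\dots,e_n$ of $\nu^\perp$. We extend it along the curves by solving
\[
\partial_\nu e_i=-(e_i\cdot\kappa)\,\nu.
\]
This equation preserves the orthonormality of $e_1,\dots,e_n,\nu$.

Define the $1$-forms $\theta_{ij}=e_j\cdot de_i=-\theta_{ji}$ and $\alpha_i=\nu\cdot de_i$. Then $de_i=\sum_k\theta_{ik}e_k+\alpha_i\nu$, and therefore
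\begin{equation}\label{eq:structure}
d\theta_{ij}=\sum_k\theta_{jk}\wedge\theta_{ik}+\alpha_j\wedge\alpha_i.
\end{equation}
Put $h_{ik}=D^2u(e_i,e_k)/|\nabla u|$ and $\kappa_i=e_i\cdot\kappa=e_i\cdot\nabla w$. We have
\[
\theta_{ij}(\nu)=0,\qquad\alpha_i(\nu)=-\kappa_i,\qquad\alpha_i(e_k)=-h_{ik}.
\]
We write $\theta_{ijk}=\theta_{ij}(e_k)$, and $\theta$ for the array of these numbers.

\medskip\noindent
\textbf{Step 2: $\theta$ is of second order.} We evaluate \eqref{eq:structure} on the pair $(\nu,e_k)$. Since $\theta_{ij}(\nu)=0$ and $|[\nu,e_k]|\lesssim|D\nu|$, we get
\begin{equation}\label{eq:transport}
\partial_\nu\theta_{ijk}=\kappa_jh_{ik}-\kappa_ih_{jk}+O(|D\nu|\,|\theta|).
\end{equation}
Thus $|\partial_\nu\theta|\lesssim b^2/\ell^2+\ve_0|\theta|/\ell$. On $\Sigma$ the forms $\theta_{ij}$ vanish on $\nu$, and they are $O(|D\nu|)$ on the tangent space of $\Sigma$, which is close to $\nu^\perp$. So $|\theta|\lesssim1/c_1$ there. We use $\ell$ as a parameter on the arc from $z$ to $\Pi(z)$. By Gronwall's inequality and \eqref{eq:bflow}, if $\ve_0$ is small,
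\begin{align*}
|\theta(z)|&\lesssim\frac1{c_1}\Big(\frac{c_1}{\ell(z)}\Big)^{1/4}+\int_{\ell(z)}^{c_1}\Big(\frac t{\ell(z)}\Big)^{1/4}\,b(z)^2\Big(\frac t{\ell(z)}\Big)^{1/4}\,\frac{dt}{t^2}\\
&\lesssim c_1^{-3/4}\ell(z)^{-1/4}+\frac{b(z)^2}{\ell(z)}.
\end{align*}
In $\RR$ we have $\ell<c_1^2$, and so $c_1^{-3/4}\ell^{-1/4}\leq\ell^{-3/4}\leq b^2/\ell$. Differentiating $\nu\cdot\nabla\chi_m=0$ gives $|\partial_\nu\nabla\chi_m|\leq|D\nu|\,|\nabla\chi_m|$, so the same argument applies to $\nabla\chi_m$. We conclude that
\begin{equation}\label{eq:theta}
|\theta|+|\nabla\chi_m|\lesssim b^2/\ell\qquad\text{in }\RR.
\end{equation}

\medskip\noindent
\textbf{Step 3: the vector field.} Since $u$ is harmonic,
\[
\Delta w=\frac{|D^2u|^2-2|D^2u\,\nu|^2}{|\nabla u|^2}=|h|^2-(\tr h)^2.
\]
Set $T_i=\sum_j\theta_{ijj}$. We evaluate \eqref{eq:structure} on $(e_i,e_j)$ and we sum over $i,j$. The right hand side gives $|h|^2-(\tr h)^2+O(|\theta|^2)$. The component of $[e_i,e_j]$ in $\nu^\perp$ is $O(|\theta|)$, so the left hand side gives $2\sum_i\partial_{e_i}T_i+O(|\theta|^2)$. Hence
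\[
\Delta w=2\sum_i\partial_{e_i}T_i+O(|\theta|^2).
\]
For the $m$-th cap, define $V_m=-2\sum_iT_ie_i$. Since $\dv e_i=T_i-\kappa_i$,
\[
\dv V_m=-2\sum_i\partial_{e_i}T_i+2\sum_iT_i\kappa_i+O(|\theta|^2)=-\Delta w-\nabla w\cdot V_m+O(|\theta|^2).
\]
By \eqref{eq:theta}, $V_m$ satisfies a) and b) where it is defined. It satisfies c) by \eqref{eq:transport}, because $\tr h=\dv\nu$ and $\sum_{i,j}h_{ij}\kappa_je_i=\partial_\kappa\nu$.

Finally, take $V=\chi_1V_1+\chi_2V_2$. Properties a) and c) are preserved, since $\partial_\nu\chi_m=0$. The additional term $\sum_m\nabla\chi_m\cdot V_m$ in b) is $O(b^4/\ell^2)$ by \eqref{eq:theta}.
\end{proof}

Given a $C^2$ function $\phi$ of one variable, we set
\[
Y_\phi=\phi(w)\,\nabla u-u\,\phi'(w)\,(\nabla w+V).
\]
From Theorem \ref{teo:key} and $\Delta u=0$ we deduce that
\begin{gather}
|Y_\phi-\phi(w)\nabla u|\lesssim\ve_0\,|\phi'(w)|\,|\nabla u|,\label{eq:Y}\\
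-\dv Y_\phi=u\,\Big[\phi''(w)|\nabla w|^2+\big(\phi''(w)-\phi'(w)\big)\nabla w\cdot V+\phi'(w)\,O(b^4/\ell^2)\Big].\label{eq:divY}
\end{gather}
The next lemma plays the role of the optional stopping theorem.

\begin{lema}\label{lema:stop}
Suppose that $\mathcal B=\{B(x_j,r_j)\}_j$ is a finite family of disjoint good balls with $r_j\leq c_2/2$. Then the balls $B_j'=B(x_j+\frac13r_j\nn_{x_j,r_j},\,r_j/100)$ are contained in $\RR$, and $|\nabla u|\approx\Theta(x_j,r_j)$ in $B_j'$. Let $G\geq0$ be a function and $Y$ a locally Lipschitz vector field on $\RR$ such that $|Y-G\nabla u|\leq G|\nabla u|/20$. Then
\[
\sum_j\omega(B(x_j,r_j))\,\inf_{B_j'}G\lesssim\frac1{c_2}\int_{\RR\cap\{\ell\geq c_2/5\}}|Y|\,dz+\int_\RR(-\dv Y)_+\,dz.
\]
\end{lema}

\begin{proof}
The balls are disjoint, so $D(x_j)=r_j$. For $z\in B_j'$ we have $0.32\,r_j\leq d(z)\leq|z-x_j|\leq0.35\,r_j$. Hence $0.65\,r_j\leq D\leq1.35\,r_j$ and $1/5<\ell/D<3/5$ in $B_j'$. Together with Lemma \ref{lema:interior}, this proves the first assertion.

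Let $\zeta$ be the continuous function that equals $0$ on $(-\infty,1/5]$, equals $1$ on $[3/5,\infty)$, and is affine in between. Put $\eta=\zeta(\ell/D)$ and $\eta_*=\zeta(\ell/c_2)$. Where $1/5<\ell/D<3/5$ we have $\nabla\eta=\frac5{2D}(\nabla\ell-\frac\ell D\nabla D)$, and so
\[
\partial_\nu\eta\geq\frac1{2D},\qquad|\nabla\eta|\leq\frac5D.
\]
It follows that $Y\cdot\nabla\eta\geq\frac12G\,|\nabla u|\,\partial_\nu\eta\geq0$ almost everywhere in $\RR$, and that
\[
\int_{B_j'}Y\cdot\nabla\eta\gtrsim\omega(B(x_j,r_j))\,\inf_{B_j'}G.
\]
By \eqref{eq:compact}, $\eta(1-\eta_*)$ has compact support in $\RR$. Therefore
\[
\int(1-\eta_*)\,Y\cdot\nabla\eta=\int\eta\,Y\cdot\nabla\eta_*-\int\eta(1-\eta_*)\dv Y.
\]
Since $\eta_*=0$ on each $B_j'$ and $|\nabla\eta_*|\lesssim1/c_2$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{teo:main}}

Let $E=\{x\in\partial\Omega:J_4(x,0)<\infty\}$. The main point is that a one-sided bound for $\log\Theta$ forces a two-sided one.

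\begin{lema}\label{lema:twosided}
Let $\sigma\in\{1,-1\}$. For $\omega$-almost every $x\in E$, if $\sigma\log\Theta(x,r)$ is bounded above as $r\to0$, then it is also bounded below.
\end{lema}

\begin{proof}
By \eqref{eq:mono}, $\beta(x,r)\to0$ for every $x\in E$. By the differentiation theorem for Radon measures, $\liminf_{r\to0}r^{-n-1}\omega(B(x,r))>0$ for $\omega$-almost every $x$. At such a point \eqref{eq:upper} gives $M(x,r)\gtrsim_xr^2$. Since $K>4$, there are arbitrarily small dyadic radii with $0<M(x,r)\leq KM(x,r/2)$.

So, after a countable decomposition and a dilation of each piece, it is enough to consider a bounded Borel set $F_0\subset E$ and a number $A\geq1$ such that, for all $x\in F_0$ and $0<r\leq1$,
\[
B(x,r)\text{ is good},\qquad\sigma\log\Theta(x,r)\leq A,\qquad\int_0^1b(x,t)^4\,\frac{dt}t\leq A.
\]
Here we used \eqref{eq:bJ}. By the differentiation theorem again, it suffices to prove the lower bound almost everywhere in
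\[
F=\{x\in F_0:\ \omega(B(x,r))\leq A_1\,\omega(F_0\cap B(x,r))\text{ for }0<r\leq1\},
\]
for each fixed $A_1$. Below, $C'$ denotes constants that may depend on $\Omega$, $p$, $F_0$, $A$ and $A_1$.

Let $\mathcal B=\{B(x_j,r_j)\}_j$ be any finite family of disjoint balls centered in $F$ with $r_j\leq c_2/2$, and let $\RR$ be the associated region. For $z\in\RR$, Lemma \ref{lema:interior} gives $|\nabla u(z)|\approx\Theta(x_j,2D(z))$ for some $j$ with $|z-x_j|\leq D(z)<8\ell(z)$. Hence
\[
\frac{u(z)}{\ell(z)^2}=\frac{|\nabla u(z)|}{\ell(z)}\lesssim A_1\,\frac{\omega\big(F_0\cap B(z,32\ell(z))\big)}{\ell(z)^{n+1}}.
\]
For $x\in F_0\cap B(z,32\ell(z))$ we have $|z-x|\approx\ell(z)$ and $b(z)\approx b(x,|z-x|)$. By Fubini's theorem,
\begin{equation}\label{eq:carleson}
\int_\RR\frac{u\,b^4}{\ell^2}\,dz\lesssim A_1\int_{F_0}\int_{B(x,1)}\frac{b(x,|z-x|)^4}{|z-x|^{n+1}}\,dz\,d\omega(x)\leq C'.
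\end{equation}

Also, $\sigma w\leq A'-1$ in $\RR$, with $A'=A+C$. We take
\[
\phi(t)=1+\log(A'-\sigma t).
\]
On the range of $w$ we have $|\phi'|\leq1\leq\phi$ and $\phi''=-(\phi')^2$. By \eqref{eq:divY},
\[
-\dv Y_\phi\leq u\,\big[-(\phi')^2|\nabla w|^2+2|\phi'|\,|\nabla w|\,|V|+Cb^4/\ell^2\big]\leq u\,\big[|V|^2+Cb^4/\ell^2\big]\lesssim\frac{u\,b^4}{\ell^2}.
\]
The region $\RR$ lies within distance $1$ of $F_0$. Where $\ell\geq c_2/5$ we have $|\nabla u|=u/\ell\leq C'$, and so $|Y_\phi|\leq2\phi(w)e^w\leq C'$. By \eqref{eq:Y} we may apply Lemma \ref{lema:stop} with $G=\phi(w)$. Using \eqref{eq:carleson}, we obtain
\begin{equation}\label{eq:logbound}
\sum_j\omega(B(x_j,r_j))\,\inf_{B_j'}\phi(w)\leq C',
\end{equation}
with $C'$ independent of the family.

For large $t$, let $F_t$ be the set of $x\in F$ such that $\sigma\log\Theta(x,r)<-t$ for some $r\leq c_2/2$. By the $5r$-covering theorem, there are disjoint balls $B(x_j,r_j)$ of this kind such that the balls $B(x_j,5r_j)$ cover $F_t$. By Lemma \ref{lema:linear}, $\omega(B(x_j,5r_j))\lesssim\omega(B(x_j,r_j))$. Moreover, $\phi(w)\geq\log(t-C)$ in $B_j'$. Applying \eqref{eq:logbound} to finite subfamilies, we get $\omega(F_t)\leq C'/\log(t-C)$, which tends to $0$ as $t\to\infty$.
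\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Let $E_1$ be the set of $x\in E$ at which $|\log\Theta(x,r)|$ stays bounded as $r\to0$. By Lemma \ref{lema:twosided}, $\omega$-almost every point of $E\setminus E_1$ satisfies (ii). By \cite[Theorem 6.9]{MAT}, the points satisfying (ii) form an $\HH^n$-null set. By the same theorem, $E_1$ has $\sigma$-finite $\HH^n$ measure, and $\omega$ and $\HH^n$ are mutually absolutely continuous on it. Theorem \ref{teo:seven}, applied to the component of $\Omega$ that contains $p$, shows that $E_1$ is $n$-rectifiable. The differentiation theorem and the density theorem for rectifiable sets \cite[Theorem 16.2]{MAT} now give (i) at $\omega$-almost every point of $E_1$.
\end{proof}

\section{Proof of Theorem \ref{teo:lil}}

We fix $\lambda\in[-1/2,1/2]$ and we denote
\[
\gamma(x,r)=\lambda^2\beta(x,r)^2+\beta(x,r)^4,\qquad m(x,r)=\Big(\frac{M(x,r)}r\Big)^{1+\lambda}r^n.
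\]
No constant in this section depends on $\lambda$. First we prove an exponential estimate over a run of flat scales. Then we join the different runs. Each junction costs a constant factor, which is paid for by the term $\beta^4$.

\subsection{Flat scales}

\begin{lema}\label{lema:flat}
There is $C_1=C_1(n)\geq1$ such that, for every finite family of disjoint good balls $B(x_j,r_j)$ whose centers lie in a ball of radius $1$,
\[
\sum_jm(x_j,r_j)\exp\Big(-C_1\int_{r_j}^1\gamma(x_j,t)\,\frac{dt}t\Big)\leq C_1\max_jm(x_j,1).
\]
\end{lema}

\begin{proof}
The number of balls with $r_j>c_2/2$ is bounded, and their contribution is estimated trivially. So we assume that $r_j\leq c_2/2$ for all $j$. On the associated region $\RR$ we set
\[
g(z,t)=\lambda^2b(z,t)^2+b(z,t)^4,\qquad\Psi(z)=\Lambda\int_{100\ell(z)}^1g(z,t)\,\frac{dt}t,
\]
where $\Lambda$ is a large dimensional constant. By \eqref{eq:b}, $|\nabla_zg|\leq8g/t$, and $g(z,t)/t^{1/2}$ is non-increasing in $t$. Hence
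\[
\int_{100\ell}^1|\nabla_zg(z,t)|\,\frac{dt}t\leq\frac{16}{100}\,\frac{g(z,100\ell)}\ell.
\]
Since $\nabla\ell=\nu+O(\ve_0)$, it follows that, almost everywhere,
\[
-\nabla\Psi=\Lambda\,\frac{g(z,100\ell)}\ell\,(\nu+\xi),\qquad\text{with }|\xi|\leq\frac14.
\]

Take $\phi(t)=e^{\lambda t}$. By \eqref{eq:Y} and \eqref{eq:b}, $-\nabla\Psi\cdot Y_\phi\gtrsim\Lambda\,g(z,\ell)\,e^{\lambda w}u/\ell^2$. By \eqref{eq:divY} and the inequality $|\lambda|b^3\leq\lambda^2b^2+b^4$, we also have $|\dv Y_\phi|\lesssim g(z,\ell)\,e^{\lambda w}u/\ell^2$. So, for $\Lambda$ large enough, the field $Y=e^{-\Psi}Y_\phi$ satisfies $\dv Y\geq0$.

We apply Lemma \ref{lema:stop} with $G=e^{\lambda w-\Psi}$. The region $\RR$ has bounded volume. Where $\ell\geq c_2/5$,
\[
|Y|\leq2\,(u/\ell)^{1+\lambda}\lesssim c_2^{-3/2}\max_jm(x_j,1).
\]
In $B_j'$ we have $\Psi\lesssim1+\int_{r_j}^1\gamma(x_j,t)\frac{dt}t$, by \eqref{eq:b} and \eqref{eq:bJ}. Finally, $\omega(B(x_j,r_j))\,e^{\lambda w}\approx m(x_j,r_j)$ in $B_j'$, by Lemma \ref{lema:linear}.
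\end{proof}

\subsection{Arbitrary scales}

For a cube $Q$ of the lattice in Section \ref{sec:cubes}, we denote by $\beta_Q$, $\gamma_Q$, $M_Q$, $m_Q$ the values of $\beta$, $\gamma$, $M$, $m$ at $(x_Q,r_Q)$. We fix a cube $Q_0$ with $2r_{Q_0}\leq\min(1,d(p))$.

\begin{lema}\label{lema:tree}
There are constants $A$ and $C_2$, depending only on $n$, such that for every finite family $\mathcal F$ of disjoint cubes contained in $Q_0$,
\[
\sum_{S\in\mathcal F}m_S\exp\Big(-A\sum_{S\subset P\subset Q_0}\gamma_P\Big)\leq C_2\,m_{Q_0}.
\]
\end{lema}

\begin{proof}
Let $\ve_1=\ve_0/300$, and say that $Q$ is \emph{bad} if $\beta_Q>\ve_1$. Put $C_2=4N_0C_1$ and
\[
T(Q)=\sum_{S\in\mathcal F,\,S\subset Q}m_S\exp\Big(-A\sum_{S\subset P\subset Q}\gamma_P\Big).
\]
We claim that $T(Q)\leq C_2m_Q$ for all $Q\subset Q_0$, and that $T(Q)\leq m_Q$ if $Q$ is bad or belongs to $\mathcal F$. This is trivial if $Q\in\mathcal F$ or if $Q$ contains no cube of $\mathcal F$. Otherwise, we may assume by induction that it holds for the descendants of $Q$.

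Every child $Q'$ of $Q$ satisfies $M_{Q'}\leq M_Q$, and so $m_{Q'}\leq8m_Q$. Thus, if $Q$ is bad and $A$ is large enough,
\[
T(Q)\leq e^{-A\ve_1^4}\,8N_0C_2\,m_Q\leq m_Q.
\]

Suppose that $Q$ is not bad. A child with $M_{Q'}\leq M_Q/K$ satisfies $m_{Q'}\leq(4/K)^{1/2}m_Q=m_Q/(2N_0)$. So all such children together contribute at most $C_2m_Q/2$ to $T(Q)$.

Now let $Q'$ be a child with $M_{Q'}>M_Q/K$. Consider the maximal cubes $S\subset Q'$ that are bad or belong to $\mathcal F$, and let $\mathcal S$ consist of those that contain some cube of $\mathcal F$. By the induction hypothesis, the contribution of $Q'$ to $T(Q)$ is at most
\begin{equation}\label{eq:contribution}
\sum_{S\in\mathcal S}m_S\exp\Big(-A\sum_{S\subsetneq P\subset Q}\gamma_P\Big).
\end{equation}
Set $\rho=\frac34r_Q$ and let $S\in\mathcal S$. By \eqref{eq:cubes},
\[
M(x_S,\rho)\leq M_Q<KM_{Q'}\leq KM(x_S,\rho/2).
\]
None of the cubes $S\subsetneq P\subset Q$ is bad. By \eqref{eq:mono}, we have $\beta(x_S,t)\leq288\,\ve_1\leq\ve_0$ for $r_S/72\leq t\leq\rho$, and
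\[
\int_{r_S/72}^\rho\gamma(x_S,t)\,\frac{dt}t\lesssim\sum_{S\subsetneq P\subset Q}\gamma_P.
\]
Therefore the disjoint balls $B(x_S,r_S/72)$ become good after a dilation by $1/\rho$. By Lemma \ref{lema:linear}, $m_S\leq C\,m(x_S,r_S/72)$. Also, $m(x_S,\rho)\leq m_Q$. If $A$ is large enough, Lemma \ref{lema:flat} shows that \eqref{eq:contribution} is at most a dimensional constant times $m_Q$. Enlarging $C_1$ from the start, we may take this constant to be $C_1$. Summing over the children, we get $T(Q)\leq(C_2/2+N_0C_1)\,m_Q\leq C_2m_Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:lil}]
It is enough to consider $x\in Q_0$. Let $\Theta_Q=\omega(B(x_Q,r_Q/2))/r_Q^n$. By \eqref{eq:cubes},
\begin{equation}\label{eq:thetaQ}
\Theta(x,r_Q/4)\lesssim\Theta_Q\leq\Theta(x,r_Q)\qquad\text{for }x\in Q.
\end{equation}
If $\omega(Q)>0$, then $\omega(Q)\,\Theta_Q^\lambda\leq\Theta_Q^{1+\lambda}r_Q^n\lesssim m_Q$, by \eqref{eq:upper}. For $\omega$-almost every $x\in Q_0$, define
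\[
X_\lambda(x)=\sup_{Q:\,x\in Q\subset Q_0}\Big(\lambda\log\Theta_Q-A\sum_{Q\subset P\subset Q_0}\gamma_P\Big).
\]
We apply Lemma \ref{lema:tree} to finite families of maximal cubes for which the expression in parentheses exceeds $t$. This gives $\omega(\{X_\lambda>t\})\leq C'e^{-t}$, with $C'$ independent of $\lambda$ and $t$. By the Borel--Cantelli lemma, for $\omega$-almost every $x$ there is $C_x$ such that $X_{\pm2^{-k}}(x)\leq2\log k+C_x$ for all $k\geq1$.

By \eqref{eq:mono}, $\sum_{Q\subset P\subset Q_0}\beta_P^q\lesssim1+J_q(x,r_Q)$ for $x\in Q$ and $q=2,4$. Write $J_q=J_q(x,r)$. Using \eqref{eq:thetaQ} and enlarging $C_x$, we deduce that
\[
|\log\Theta(x,r)|\lesssim2^{-k}J_2+2^k\,(J_4+\log k+C_x)
\]
for all small $r$ and all $k\geq1$. If $J_2(x,0)<\infty$, we take $k=1$ and we recall that $J_4\leq J_2$. Otherwise, let $J'=J_4+\log\log(10+J_2)$, and let $k$ be the least positive integer with $4^k\geq J_2/J'$. For small $r$ we have $4^k\approx J_2/J'$ and $\log k+C_x\lesssim J'$. Hence $|\log\Theta(x,r)|\lesssim\sqrt{J_2J'}$.
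\end{proof}

\section{Proof of Theorem \ref{teo:examples}}

We will build a domain in which the drift $\nabla w\cdot V$ has, on average, a prescribed sign and size $\beta^3$. We use two large dimensional parameters $R\ll N$, and we take $\delta$ small depending on them. Set
\[
s_k=N^{-k},\qquad\delta_k=\delta\,(k+1)^{-\alpha},\qquad k\geq0.
\]
Constants that depend on $N$ or $R$ carry the subscript $N$.

\subsection{The domain}

Since $n\geq2$, there are unit vectors $\xi_1,\xi_2,\xi_3\in\R^n$ with zero sum. For $x'\in\R^n$, let
\[
f(x')=\sum_{i=1}^3\cos(\xi_i\cdot x'),\qquad\Phi=\tfrac12\,\nabla f\cdot\nabla\big(f^2+|\nabla f|^2\big).
\]
Denote by $\langle\cdot\rangle$ the mean value of a trigonometric polynomial. We have $\Delta f=-f$ and $\langle f^3\rangle=3/2$. Integration by parts gives $\langle f|\nabla f|^2\rangle=\frac12\langle f^3\rangle$, and then
\begin{equation}\label{eq:mean}
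\langle\Phi\rangle=\tfrac12\big\langle f^3+f|\nabla f|^2\big\rangle=\tfrac98.
\end{equation}
Fix a smooth function $\chi\not\equiv0$ supported in the unit ball of $\R^n$, with $0\leq\chi\leq1$.

We construct smooth domains $\Omega_k$ with the following property: in each ball of radius $2s_k$ centered on $\partial\Omega_k$, the domain $\Omega_k$ is the region above the graph, over the tangent plane at the center, of a function whose Hessian is bounded by $C_0\delta_k/s_k$. Let $\Omega_0$ be a ball of radius $1/\delta$, and let $p$ be its center.

Given $\Omega_{k-1}$, choose a maximal $4Rs_k$-separated set $\{x_j\}_j\subset\partial\Omega_{k-1}$. By the \emph{coordinates at $x_j$} we mean orthogonal coordinates $(x',y)\in\R^n\times\R$ with origin $x_j$, with unit of length $s_k$, and with the $y$-axis along the inner normal. In these coordinates, $\Omega_{k-1}$ is given in $B(0,2N)$ by $y>g_j(x')$, where $|D^2g_j|\leq2C_0\delta_k/N$. We obtain $\Omega_k$ by replacing, for every $j$, this graph by that of
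\[
g_j(x')-\sigma\,\delta_k\,\chi(x'/R)\,f(x').
\]
The modified pieces are at mutual distance at least $Rs_k$, and the $C^2$ norm of $\chi(\cdot/R)f$ is bounded independently of $R$. So the required property is preserved if $C_0=C_0(n)$ and $N$ are large and $\delta$ is small.

Let $\varrho_k$ be the signed distance to $\partial\Omega_k$, positive in $\Omega_k$. Since $\|\varrho_k-\varrho_{k-1}\|_\infty\lesssim\delta_ks_k$, these functions converge uniformly. We define $\Omega=\{\lim_k\varrho_k>0\}$. Then
\begin{equation}\label{eq:close}
\Omega\triangle\Omega_k\subset\{z:\ \dist(z,\partial\Omega_k)\leq C\delta_ks_{k+1}\}.
\end{equation}
Consequently, for $x\in\partial\Omega$ and $s_{k+1}\leq r\leq s_k$,
\begin{equation}\label{eq:betaex}
\beta(x,r)\lesssim\delta_k\Big(\frac r{s_k}+\frac{s_{k+1}}r\Big)\lesssim_N\delta\,\Big(\log\frac er\Big)^{-\alpha}.
\end{equation}
This is the flatness required in the theorem, after dividing $\delta$ by a constant. From \eqref{eq:betaex} and the inequality $\delta_i\leq(1+k-i)\delta_k$ for $i\leq k$, we also get, for large $k$,
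\begin{equation}\label{eq:bex}
b(x,ts_k)\lesssim\delta_k\,\min(t,1/t)^{1/8}\qquad\text{if }x\in\partial\Omega,\quad\tfrac1{10}N^{-1/2}\leq t\leq N^{1/2}.
\end{equation}

By \eqref{eq:close}, $u$ lies between the Green functions of the balls $B(p,1/\delta\pm C\delta)$. So $0<M(x,1)\leq3M(x,1/2)$ for $x\in\partial\Omega$, and all balls centered on $\partial\Omega$ with radius at most $1$ are good. We apply Theorem \ref{teo:key} to the family of all these balls. Then $D=d$, and $V$ is defined at all points of $\Omega$ close to $\partial\Omega$. Since $u>0$ at these points, $\Omega$ is connected.

For large $k$ we define, in the coordinates at $x_j$, the cylinders
\[
U_j=\big\{|x'|\leq5R,\ \tfrac16N^{-1/2}\leq y\leq N^{1/2}\big\},\qquad U_j'=U_j\cap\big\{|x'|\leq\tfrac32R\big\}.
\]
By Lemma \ref{lema:linear} at scale $2Ns_k$ and by \eqref{eq:normals}, there are numbers $a_j>0$ such that
\begin{equation}\label{eq:aj}
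|\nabla u|=(1+O_N(\delta))\,a_j,\qquad\ell=(1+O_N(\delta))\,ys_k\qquad\text{in }U_j.
\end{equation}
The normal to $\partial\Omega_{k-1}$ varies by $O_N(\delta)$ over distances $Ns_k$. Hence the cylinders $U_j'$ are disjoint, and the cylinders $U_j$ cover the layer $\{\frac15N^{-1/2}\leq\ell/s_k\leq\frac35N^{1/2}\}$.

\subsection{The drift}

Let $\Phi_k$ be the function that equals $\chi(x'/R)^3e^{-3y}\Phi(x')$ in each $U_j'$ and vanishes elsewhere.

\begin{lema}\label{lema:drift}
Let $L\geq2$ and $\tau>0$. Suppose that $R$ is large depending on $L$ and $\tau$, that $N$ is large depending on $R$, that $\delta$ is small depending on $N$, and that $k$ is large. Then
\[
\big|s_k^2\,\nabla w\cdot V-\sigma\,\delta_k^3\,\Phi_k\big|\leq\tau\,\delta_k^3\qquad\text{wherever }1/L\leq\ell/s_k\leq L.
\]
\end{lema}

\begin{proof}
We use auxiliary parameters $L\ll L_1\ll\Lambda\ll R$, and we write $\epsilon=\delta_k$. Fix a point $z$ as in the statement. If $z\in U_j'$, we work in the coordinates at $x_j$, with $z=(x_0',y_0)$, and we set $A=\sigma\chi(x_0'/R)$. Otherwise, $z$ is at distance at least $Rs_k/3$ from all the pieces modified at step $k$. In that case we use the analogous coordinates at the point of $\partial\Omega_{k-1}$ nearest to $z$, and we set $x_0'=0$ and $A=0$. All derivatives below are taken in these coordinates.

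Let $B_t=B((x_0',0),t)$. By \eqref{eq:close}, inside $B_\Lambda$ we have
\[
\{y+\epsilon Af>\mu\epsilon\}\subset\Omega\subset\{y+\epsilon Af>-\mu\epsilon\},\qquad\text{where }\mu=C\Big(\frac\Lambda R+\frac{R^2}N\Big)\leq\frac14.
\]
By Lemma \ref{lema:linear}, \eqref{eq:normals} and \eqref{eq:bex}, after multiplying $u$ by a constant we have $|u-y_+|\lesssim\Lambda\epsilon$ in $B_\Lambda$. Set
\[
v=e^{-y}f(x'),\qquad h=\frac{u-y-\epsilon Av}\epsilon,\qquad\Gamma=\{y+\epsilon Af=2\mu\epsilon\}.
\]
In the part of $B_\Lambda$ above $\Gamma$, the function $h$ is harmonic and $|h|\lesssim\Lambda$.

The graphs just considered can be touched from below at every point by balls of radius $1$. So \eqref{eq:barrier} gives $u\lesssim\mu\epsilon$ on $\Gamma\cap B_{3\Lambda/4}$, and thus $|h|\leq C(\mu+\epsilon)$ there. Next we apply \eqref{eq:barrier} to $(|h|-C(\mu+\epsilon))_+$, extended by zero below $\Gamma$. We get $|h|\lesssim\mu+\Lambda\epsilon$ on $\{y=4\epsilon\}\cap B_{2\Lambda/3}$. In the half-ball of radius $\Lambda/2$ above this plane, split $h$ into the harmonic extensions of its values on the flat part and on the spherical part of the boundary. Using odd reflection for the second one, we obtain
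\[
|D^2h|\lesssim\tau_1:=L^2(\mu+\Lambda\epsilon)+\frac1\Lambda\qquad\text{in }\mathcal K=\Big\{|x'-x_0'|\leq1,\ \frac1{2L}\leq y\leq L_1\Big\}.
\]
Thus, in $\mathcal K$,
\[
\nabla u=(0,1)+O_\Lambda(\epsilon),\qquad D^2u=\epsilon\,\big(AD^2v+O(\tau_1)\big).
\]

We take $\delta$ so small that the terms $O_\Lambda(\epsilon)$ are absorbed in $O(\tau_1)$. Regarding $\nabla f$ as a horizontal vector, up to errors $O(\epsilon\tau_1)$ we have
\[
\nabla w=\kappa=-\epsilon Ae^{-y}\nabla f,\qquad\dv\nu=-\epsilon Ae^{-y}f,\qquad D_{x'}\nu=\epsilon Ae^{-y}D^2f.
\]
By Theorem \ref{teo:key} c),
\[
\partial_\nu V=\epsilon^2\big[A^2e^{-2y}\,\nabla(f^2+|\nabla f|^2)+O(\tau_1)\big]\qquad\text{in }\mathcal K.
\]
The integral curve of $\nu$ starting at $z$ is vertical up to an error $O_\Lambda(\epsilon)$ until it reaches $y=L_1$. At that point $|V|\lesssim\epsilon^2/L_1$, by Theorem \ref{teo:key} a). Integrating along the curve, we get, at the point $z$,
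\[
V=\epsilon^2\big[-\tfrac12A^2e^{-2y}\,\nabla(f^2+|\nabla f|^2)+O(L_1^{-1}+L_1\tau_1)\big].
\]
Therefore $\nabla w\cdot V=\epsilon^3[A^3e^{-3y}\Phi+O(L_1^{-1}+L_1\tau_1)]$. It remains to choose $L_1$, $\Lambda$, $R$, $N$ and $\delta$, in this order.
\end{proof}

\subsection{End of the proof}

Let $0<\lambda\leq1$ and $\phi(t)=e^{\sigma\lambda t}$. With $\zeta$ as in the proof of Lemma \ref{lema:stop}, for large $k$ we set
\[
\eta_k=\zeta(N^{1/2}\ell/s_k),\qquad\psi_k=\eta_k-\eta_{k-1},\qquad I_k=\int_\RR Y_\phi\cdot\nabla\eta_k\,dz.
\]
We have $0\leq\psi_k\leq1$. The function $\psi_k$ is supported in the layer covered by the cylinders $U_j$ of step $k$, and it equals $1$ where $1/L\leq\ell/s_k\leq L$. By \eqref{eq:Y} and \eqref{eq:aj},
\begin{equation}\label{eq:Ik}
I_{k-1}\approx I_k\approx H_k:=(Rs_k)^n\sum_ja_j^{1+\sigma\lambda}.
\end{equation}
By \eqref{eq:bex} and \eqref{eq:aj}, for $q=2,4$,
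\begin{equation}\label{eq:errors}
\int\psi_k\,\phi(w)\,\frac{u\,b^q}{\ell^2}\lesssim\delta_k^qH_k,\qquad\int_{\{\ell/s_k\notin[1/L,L]\}}\psi_k\,\phi(w)\,\frac{u\,b^3}{\ell^2}\lesssim L^{-3/8}\delta_k^3H_k.
\end{equation}
On the other hand, by \eqref{eq:mean},
\[
\lim_{R\to\infty}\frac1{R^n}\int_0^\infty\!\!\int_{\R^n}y\,e^{-3y}\,\chi(x'/R)^3\,\Phi(x')\,dx'\,dy=\frac18\int\chi^3=:c_3>0.
\]
The heights $y\notin[2/L,L/2]$ contribute $O(L^{-3/8})$ to this integral. Combining this with Lemma \ref{lema:drift}, \eqref{eq:aj} and the second estimate in \eqref{eq:errors}, we obtain, for large $R$,
\[
\sigma\int\psi_k\,\phi(w)\,u\,\nabla w\cdot V\geq\Big(\frac{c_3}2-CL^{-3/8}-CL^2\tau-C_N\delta\Big)\,\delta_k^3H_k\geq\frac{c_3}4\,\delta_k^3H_k.
\]
For the last inequality we choose first $L$, then $\tau$, and then the other parameters as in Lemma \ref{lema:drift}.

Since $I_k-I_{k-1}=-\int\psi_k\dv Y_\phi$, from \eqref{eq:divY} and \eqref{eq:errors} we get
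\[
I_k-I_{k-1}\leq\Big(-\frac{c_3}4\,\lambda\delta_k^3+C\lambda^2\delta_k^2+C\lambda\delta_k^4\Big)H_k.
\]
So, by \eqref{eq:Ik}, there are $c_4,c_5>0$ and $k_0$, independent of $\lambda$, such that
\[
I_k\leq(1-4c_4\lambda\delta_k^3)\,I_{k-1}\qquad\text{whenever }k>k_0\text{ and }\lambda\leq c_5\delta_k.
\]
Given $k\geq2k_0$, we take $\lambda=c_5\delta_k$ and we iterate. As $(\delta_i)_i$ is non-increasing, we obtain $I_k\leq C'\exp(-2c_4\lambda k\delta_k^3)$, with $C'$ independent of $k$.

The balls $B(x_j,5Rs_k)$ cover $\partial\Omega$. By Lemma \ref{lema:linear}, $\Theta(x,s_k)\approx_Na_j$ at the boundary points of the $j$-th ball, and the harmonic measure of this ball is $O_N(a_js_k^n)$. Therefore
\[
\int\Theta(x,s_k)^{\sigma\lambda}\,d\omega(x)\lesssim_NH_k\approx I_k.
\]
By Chebyshev's inequality,
\[
\omega\big(\{x:\ \sigma\log\Theta(x,s_k)>-c_4\,k\,\delta_k^3\}\big)\lesssim_NC'\exp\big(-c_4c_5\,k\,\delta_k^4\big).
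\]
Since $k\delta_k^4\approx\delta^4k^{1-4\alpha}$ and $\alpha<1/4$, the right hand side is summable in $k$. By the Borel--Cantelli lemma, $\sigma\log\Theta(x,s_k)\leq-c\,\delta^3k^{1-3\alpha}$ for $\omega$-almost every $x$ and all large $k$. For $s_{k+1}\leq r\leq s_k$ we have $\log\Theta(x,r)=\log\Theta(x,s_k)+O_N(1)$ and $k\approx_N\log\frac1r$. As $N$ depends only on $n$, this completes the proof of Theorem \ref{teo:examples}.\qed

\end{document}
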